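\documentclass[12pt,leqno,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
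\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\kod}{\bar\kappa}
\newcommand{\m}{\setminus}
\newcommand{\dl}[1]{\frac{d#1}{#1}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newcommand{\fin}{\hspace*{\fill}$\square$\vspace*{2mm}}

\begin{document}

\title[Bifurcation set and unknotted planes]{Polynomials on $\bC^3$ with empty bifurcation set, and unknotted planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial on $\bC^2$ without bifurcation values is a coordinate, and on $\bC^4$ this is false. We prove that it is true on $\bC^3$. We also prove that a polynomial on $\bC^3$ with two fibres isomorphic to $\bC^2$ is a coordinate. It follows that an algebraically embedded plane in $\bC^3$ is rectifiable as soon as it is topologically unknotted, and that any two disjoint planes can be rectified simultaneously.
\end{abstract}

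\maketitle

\section{Introduction}

The bifurcation set $B(f)$ of a polynomial map $f:\bC^n\to\bC^k$ consists of the values over no neighbourhood of which $f$ is a trivial C$^\infty$-fibration. It is well understood when the fibres are curves. For $n=2$, $k=1$, the regular values in $B(f)$ are detected by the Euler characteristic of the fibres \cite{Su,HL}. Joi\c ta and Tib\u ar \cite{JT} extended this test to all $n=k+1$, by adding the condition that no component disappears at infinity. The best known application of the test is the theorem of Suzuki \cite{Su}, found independently by Abhyankar and Moh \cite{AM}: \emph{a polynomial on $\bC^2$ with one fibre isomorphic to $\bC$ is a coordinate}, i.e.\ a component of a polynomial automorphism. In particular, only coordinates have empty bifurcation set in two variables.

In three variables the fibres are surfaces. There are many contractible affine surfaces other than $\bC^2$, and some of them are general fibres of polynomials (\S\ref{s:example}). The Abhyankar--Sathaye conjecture predicts that one fibre isomorphic to $\bC^2$ still forces $f$ to be a coordinate. This is known for special equations \cite{Sa,Ru,Wr}, and the planes of degree three and four have been classified \cite{BvS,Ku}. The main general result is Kaliman's theorem \cite{Ka}, which requires infinitely many fibres to be planes. In four variables even that is not enough: \cite{OA} constructs a polynomial submersion which is not a coordinate although all its fibres are isomorphic to $\bC^3$. By \cite[Corollary 31]{Me}, its bifurcation set is empty.

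We show that in three variables topological triviality implies algebraic triviality, and that two planes suffice. \emph{Acyclic} will always mean that the reduced integral homology vanishes.

\begin{theorem}\label{t:main}
For a non-constant polynomial $f:\bC^3\to\bC$ the following are equivalent:
\begin{enumerate}[\rm (a)]
\item $f$ is a coordinate;
\item $B(f)=\emptyset$;
\item $f$ is a locally trivial topological fibration;
\item $f$ has no critical point and its general fibre is acyclic;
\item the general fibre of $f$ is acyclic and one fibre is isomorphic to $\bC^2$;
\item two fibres of $f$ are isomorphic to $\bC^2$.
\end{enumerate}
\end{theorem}

For embedded planes this has the following meaning.

\begin{theorem}\label{t:planes}
For a closed subvariety $P\subset\bC^3$ isomorphic to $\bC^2$ the following are equivalent:
\begin{enumerate}[\rm (a)]
\item some polynomial automorphism of $\bC^3$ maps $P$ onto a linear plane;
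\item some homeomorphism of $\bC^3$ maps $P$ onto a linear plane;
\item the infinite cyclic cover of $\bC^3\m P$ is acyclic;
\item $P$ is disjoint from some nonsingular acyclic closed algebraic surface in $\bC^3$.
\end{enumerate}
Moreover, any two or more pairwise disjoint such subvarieties are mapped onto parallel linear planes by a single polynomial automorphism.
\end{theorem}

We do not prove the conjecture for a single plane. Theorem \ref{t:planes} reduces it to the purely topological statement (c).

Both theorems are deduced from Kaliman's theorem and the next result, in which $\kod$ denotes the logarithmic Kodaira dimension.

\begin{theorem}\label{t:exotic}
Let $f:\bC^3\to\bC$ be a polynomial whose general fibre is acyclic with $\kod\ge0$. Then every nonsingular fibre of $f$ has $\kod\ge 0$, and at least one fibre is singular.
\end{theorem}

Nothing is assumed here about the singularities of $f$ at infinity. The case $\kod=1$ is handled by an explicit differential form. In the case $\kod=2$ we control infinity by the following statement, and then use a deep theorem of Palka and Koras \cite{PK}.

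\begin{theorem}\label{t:reduction}
Let $T\subset\bC$ be a Zariski neighbourhood of $0$, and let $\cS\to T\m\{0\}$ be a smooth affine family of acyclic surfaces whose generic fibre has $\kod=2$. After a base change $t=\tau^n$ and after shrinking $T$, the log canonical models of the fibres extend to a projective family $(\cY,\cD)\to T$ with $K_\cY+\cD$ relatively ample, such that:
\begin{enumerate}[\rm (a)]
\item $\cU:=\cY\m\cD$ is affine and coincides with $\cS$ over $\tau\ne0$;
\item the fibre $U$ of $\cU$ over $0$ is a nonsingular acyclic surface with $\kod=2$;
\item the pair $(\cY,\cD)$ is locally analytically a product over $T$.
\end{enumerate}
\end{theorem}

Several of the tools have earlier sources. The logarithmic Bogomolov--Miyaoka--Yau inequality is a standard tool for acyclic surfaces, see \cite{MT,PK}. Proposition \ref{p:constant} is a sheaf version of the decomposition of the homology of the general fibre into vanishing cycles, see \cite{NN}. Lemma \ref{l:iso} is a form of Jelonek's theorem on the uniruledness of non-properness sets \cite{Je}, and we prove it by Makar-Limanov's method of graded derivations \cite{ML}.

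\section{Acyclic fibres and the main examples}\label{s:example}

We write $X=\bC^3$, $R=\bC[x_1,x_2,x_3]$ and $F_c=f^{-1}(c)$. Fibres carry their scheme structure, so $F_c$ is nonsingular exactly when $c$ is a regular value. A nonsingular acyclic algebraic surface is called a \emph{homology plane}. One such fibre already controls the homology of all the others.

\begin{proposition}\label{p:constant}
Assume that $F_0$ is a homology plane. Then all nonsingular fibres of $f$ are acyclic in each of the following cases:
\begin{enumerate}[\rm (a)]
\item a second fibre is a homology plane;
\item the infinite cyclic cover $\{(x,s)\in X\times\bC\mid f(x)=e^s\}$ of $X\m F_0$ is acyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Bbbk$ be a finite field and let $\cK$ be the cone of the trace morphism $Rf_!\Bbbk\to\Bbbk[-4]$. The trace is an isomorphism on cohomology with compact supports, so $R\Gamma_c(\bC,\cK)=0$. By Poincar\'e duality, the stalk of $\cK$ at a regular value $c$ vanishes if and only if $F_c$ is $\Bbbk$-acyclic. Hence $\cK_0=0$ and $R\Gamma_c(\bC^*,\cK)=0$.

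A perverse sheaf $\mathcal P$ on $\bC^*$ has $H^i_c=0$ for $i\ne0,1$, and $\chi_c(\bC^*,\mathcal P)$ is the sum of the dimensions of its spaces of vanishing cycles (see e.g.\ \cite{Di}). By the first property, the perverse spectral sequence of $\cK_{|\bC^*}$ degenerates, so its perverse cohomology sheaves have $\chi_c=0$. By the second, they are shifted local systems. Thus $Rf_!\Bbbk$ has locally constant cohomology on $\bC^*$. The same holds for $Rf_*\Bbbk$, by Verdier duality.

In case (a) we get $\cK=0$. In case (b), the cover has the $\Bbbk$-cohomology of the general fibre, and again $\cK=0$. Since $\Bbbk$ is arbitrary and the fibres have finitely generated homology, the claim follows.
\end{proof}

In particular, if the general fibre is acyclic, then so is every nonsingular fibre. The next examples show the role of the hypotheses in Theorem \ref{t:main}.

\begin{example}
For coprime $a>b\ge2$, let
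\[f(x,y,z)=\frac{(xz+1)^a-(yz+1)^b}{z}.\]
All fibres $F_c$ with $c\ne0$ are nonsingular and contractible, with $\kod=1$ \cite{tDP}. The fibre $F_0$ is singular along the curve $xz=yz=-1$. So an acyclic general fibre is not sufficient by itself, and the two planes in (f) cannot be replaced by contractible surfaces.
\end{example}

\begin{example}
Let $S$ be any homology plane. Blow up $S\times\bC$ at one point in each of two fibres, and delete the strict transforms of these fibres. The result is an acyclic affine threefold with a submersion onto $\bC$ having two fibres $\bC^2$, while all other fibres are $S$. So the proof has to use more than the homology of $\bC^3$.
\end{example}

\begin{example}
On the contractible Russell cubic $\{x+x^2y+z^2+t^3=0\}\subset\bC^4$, the function $y$ has a plane as its zero fibre, and $b_2=2$ for all other fibres. Proposition \ref{p:constant} holds on this threefold too. This is why it does not settle the case of a single plane.
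\end{example}

\section{Preliminary results}\label{s:prelim}

We collect the known results that we need. We use the terms lc, slc, klt, plt, dlt and snc as in \cite{KM,Ko2}.

\begin{theorem}\label{t:hp}
Let $S$ be a homology plane.
\begin{enumerate}[\rm (a)]
\item \cite{Fu} The surface $S$ is affine and factorial, and its units are constant. In any snc completion $\bar S$, the boundary is a tree of rational curves whose classes form a basis of $H^2(\bar S,\bZ)$, and $H^1(\cO_{\bar S})=H^2(\cO_{\bar S})=0$.
\item \cite{Fu,Miy} Either $S\simeq\bC^2$, or $\kod(S)\in\{1,2\}$.
\item \cite{Za,MT} If $\kod(S)=2$, then no closed algebraic curve in $S$ is homeomorphic to $\bC$.
\item \cite{GM}, \cite[Ch.~3, \S4]{Miy} If $\kod(S)=1$, the Iitaka fibration is a surjective morphism $\pi:S\to\bP^1$ with irreducible fibres. One fibre is $mL$, where $L\simeq\bC$ and $m\ge1$. On $S\m L$ the map $\pi$ is a Seifert $\bC^*$-fibration with at least two multiple fibres. The multiplicities of the fibres of $\pi$ are pairwise coprime.
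\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:kaliman}\cite{Ka}
A polynomial on $\bC^3$ whose general fibres are isomorphic to $\bC^2$ is a coordinate. \fin
\end{theorem}

The next statement is a weak form of the logarithmic Bogomolov--Miyaoka--Yau inequality, in which we have discarded the orbifold correction terms.

\begin{theorem}\label{t:bmy}\cite[Theorem 0.1]{La}
Let $(Z,\Delta)$ be a projective lc surface pair with $\Delta$ reduced and $K_Z+\Delta$ semiample. Then $(K_Z+\Delta)^2\le3\chi(Z\m\Delta)$. \fin
\end{theorem}

For a singular surface, $\kod$ means that of a resolution.

\begin{proposition}\label{p:quotient}
If a finite group $G$ acts on a homology plane $S$ with $\kod(S)=2$, then $\kod(S/G)\ge0$.
\end{proposition}

\begin{proof}
We may assume that the action is faithful and that $G\neq1$. By Smith theory, the fixed locus of an element of prime order $\ell$ is non-empty and $\mathbb F_\ell$-acyclic. It is nonsingular, so it is a point or a copy of $\bC$. The second case is excluded by Theorem \ref{t:hp}(c). Hence $G$ acts freely outside a non-empty finite set, and $S/G$ is a singular normal $\bQ$-acyclic surface whose smooth locus has $\kod=2$. By \cite[Theorem 1.1]{PK}, which extends \cite{KR}, such a surface cannot have $\kod=-\infty$.
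\end{proof}

Let $W$ be a nonsingular variety. We say that a rational section of $(\Omega^q_W)^{\otimes r}$ is \emph{of logarithmic type} if it has at most logarithmic poles along every prime divisor of every nonsingular birational model of $W$. This property is preserved by products and by dominant pull-backs, and the forms $dh/h$ have it. The inequality $\kod(W)\ge0$ means that there is a non-zero regular pluricanonical form of logarithmic type on $W$. We also use the following fact \cite[3.2.14]{De}:
\begin{equation}\label{eq:deligne}
\text{a non-zero regular $q$-form of logarithmic type is non-zero in $H^q(W,\bC)$.}
\end{equation}

Let now $F=F_0$ be a nonsingular irreducible fibre of $f$, and let $\nu$ be the order of vanishing along $F$. For $h\in\bC(X)^*$ we denote by $\tilde h$ the restriction of $hf^{-\nu(h)}$ to $F$.

\begin{lemma}\label{l:forms}
\begin{enumerate}[\rm (a)]
\item If $\tilde h$ is constant, then $\dl h\wedge\dl f$ is $f$ times a form with at most a logarithmic pole along $F$.
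\item The form $\dl{h_1}\wedge\dl{h_2}\wedge\dl f$ has residue $\dl{\tilde h_1}\wedge\dl{\tilde h_2}$ along $F$. It has a pole along $F$ only if $\tilde h_1$ and $\tilde h_2$ are algebraically independent.
\item A non-zero pluricanonical form of logarithmic type which is regular on $X\m F$ has a pole along $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), write $hf^{-\nu(h)}=h_0=c+fh_1$ with $c\in\bC^*$ and $\nu(h_1)\ge0$. Then $\dl h\wedge\dl f=f\,\frac{dh_1}{h_0}\wedge\dl f$. Part (b) is immediate, and (c) holds because $\kod(\bC^3)=-\infty$.
\end{proof}

\section{Proof of Theorem \ref{t:reduction}}\label{s:reduction}

We take the stable limit of the family and show, in four steps, that the equality $\chi=1$ leaves no room for it to degenerate. We shrink $T$ whenever necessary, and $S_\tau$ denotes a fibre of $\cS$ with $\tau\neq 0$ small.

\step{Step 1. The stable limit is irreducible.}
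We apply semistable reduction and the minimal model program to an snc completion of $\cS$, see \cite[Ch.~7]{KM}, \cite{KMM}, \cite[Ch.~2]{Ko2}. After a base change $t=\tau^n$ we obtain a projective $\bQ$-factorial family $\cZ\to T$ with reduced special fibre $Z=\sum Z_i$ and a reduced horizontal boundary $\cB$. The pair $(\cZ,\cB+Z)$ is dlt, and $K_\cZ+\cB$ is relatively semiample. Let $\rho:(\cZ,\cB)\to(\cY,\cD)$ be the morphism to the log canonical model. The special fibre $(Y,D)$ of this model is slc. By uniqueness, the Galois group $\mu_n$ acts on $(\cY,\cD)$.

No curve meeting $\cS$ is contracted in this process. Indeed, let $C$ be such a curve on a partial contraction $(\bar S,\Delta)$ of the geometric generic fibre. Then $C^2<0$ and $(K+\Delta)\cdot C\le0$, hence $(K+\Delta+C)\cdot C<0$. Each point of the normalization of $C$ lying over $\Delta$ or over a singular point of $C$ has coefficient at least $1$ in the different. So the normalization is $\bP^1$ and has at most one such point. As $C$ meets $\Delta$, we get $C\m\Delta\simeq\bC$, against Theorem \ref{t:hp}(c). Since the boundary is connected, we conclude that
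\[\cS=\cZ\m(\cB\cup Z)=\cY\m(\cD\cup Y).\]

For a point $p$ of the special fibre of a model, let $M_p$ be the Milnor fibre at $p$, i.e.\ the intersection of $S_\tau$ with a small ball centred at $p$. Then
\begin{equation}\label{eq:count1}
1=\chi(S_\tau)=\int_Z\chi(M_p)\,d\chi .
\end{equation}
Suppose that $p$ lies on at least two components of $\cB+Z$. Near $p$, the pair is the quotient of an snc pair by a finite group acting freely in codimension one \cite[Theorem 16.15]{Ko1}. This action is free over the nonsingular variety $\cS$. So $M_p$ has a finite cover homotopy equivalent to a torus of positive dimension, and $\chi(M_p)=0$.

Let $\Delta_i$ be the reduced intersection of $Z_i$ with the other components of $\cB+Z$. If $p\in Z_i\m\Delta_i$, then $M_p$ smooths a normal surface germ. Hence $b_1(M_p)=0$ by \cite{GS}, and $\chi(M_p)\ge1$. Therefore \eqref{eq:count1} gives
\[\sum_i\chi(Z_i\m\Delta_i)\le1 .\]
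By adjunction, $K_{Z_i}+\Delta_i$ is the restriction of $K_\cZ+\cB$. By Theorem \ref{t:bmy}, each term of the sum is non-negative, and it is positive if $(K_{Z_i}+\Delta_i)^2>0$. The $Z_i$ with this last property correspond to the components of $Y$. Hence $Y$ is irreducible.

\step{Step 2. The singularities of $U=Y\m D$.}
The generic fibre of $\cS$ has trivial Picard group, by Theorem \ref{t:hp}(a) and Hilbert's Theorem 90. So $\cS$ has a nowhere vanishing $3$-form $\Omega$. Since $U$ is reduced and irreducible, we can multiply $\Omega$ by a power of $\tau$ so that it generates the canonical sheaf of $\cU=\cY\m\cD$. Thus $U$ is a Gorenstein slc surface. By \cite[Theorem 4.21]{KSB}, its singular points are Du Val points, normal crossing points, pinch points, simple elliptic points, cusps or degenerate cusps.

We exclude the last three types. Such a point $p$ is the image of an lc centre of the normalization of $U$. So $\rho$ maps to $p$ a stratum of $Z$ of dimension at most one. Take a minimal such stratum. It is disjoint from $\cB$, and it is either a triple point or a complete double curve without triple points. Near it, $\Omega/\tau$ generates $K_\cZ+Z$. The iterated residue of $\Omega/\tau$ is therefore a non-zero number at the triple point, or a non-zero holomorphic $1$-form on the curve.

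In the first case take the vanishing $2$-torus in $S_\tau$. In the second take the torus swept out by the vanishing circles over a loop along which the $1$-form has non-zero period. The integral of the closed $2$-form $\Omega/d\tau$ over this torus has a non-zero limit as $\tau\to0$. This is impossible, since $H_2(S_\tau)=0$.

Let $C\subset U$ be the double curve. We now claim that
\begin{equation}\label{eq:local}
\begin{array}{ll}
\chi(M_p)\ge2&\text{at a Du Val point,}\\
\chi(M_p)\ge1&\text{at a pinch point,}\\
\chi(M_p)\ge0&\text{at a normal crossing point,}
\end{array}
\end{equation}
and that $\chi(M_p)=0$ at a general point of $C$. Only the second and third inequalities need an argument. Here $M_p$ is a connected Stein surface, so $\chi(M_p)\ge1-b_1(M_p)$. As $U$ has hypersurface singularities, the vanishing cycles form a shifted perverse sheaf supported on $C$. Hence $H^1(M_p,\bQ)$ injects into the sections, over the punctured germ of $C$, of the rank one local system of transversal vanishing cohomology. This gives $b_1(M_p)\le1$. Around a pinch point the local system has monodromy $-1$, so $b_1(M_p)=0$ there.

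\step{Step 3. The surface $U$ is a homology plane.}
We do not know yet that $\cD$ is $\bQ$-Cartier. Let therefore $\cY'\to\cY$ be the log canonical model over $\cY$ of the klt pair $(\cZ,(1-\varepsilon)\cB)$, for small $\varepsilon>0$ \cite{BCHM}. Let $\cD'$ be the transform of $\cB$, and $Y'$ the special fibre. Then $(\cY',\cD'+Y')$ is crepant over $(\cY,\cD+Y)$, and $-\cD'$ is $\bQ$-Cartier and ample over $\cY$. In particular $\cY'\m\cD'=\cU$.

Fix a field $\Bbbk$. Extend the constant sheaf $\Bbbk$ on $\cS$ by zero across $\cD'$, and let $\Psi$ be its complex of nearby cycles on $Y'$. The hypercohomology of $\Psi$ is $H^*_c(S_\tau,\Bbbk)$. At the generic points of $\cD'\cap Y'$, the pair $(\cY',\cD'+Y')$ is lc and $Y'$ is Cartier, so the pair is snc. At snc points of $\cD'\cap Y'$ the stalk of $\Psi$ vanishes.

Let $p$ be one of the finitely many other points of $\cD'\cap Y'$, and let $z$ be a local equation at $p$ of a multiple of $\cD'$. The stalk $\Psi_p$ is the cohomology of the pair $(N,N\cap\{z=0\})$, where
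\[N=\overline B_r(p)\cap\{|z|\le\delta\}\cap Y'_\tau,\qquad 0<|\tau|\ll\delta\ll r\ll1 .\]
The part of $N$ on the sphere $\partial B_r(p)$ is close to the snc locus. So, away from $z=0$, the restriction of $z$ to this part is a submersion. It follows that the critical set of $z$ on the manifold $N\m\{z=0\}$ is a compact analytic subset of a ball, hence finite. Thus, up to homotopy, $N$ is obtained from $N\cap\{z=0\}$ by attaching some number $\lambda_p\ge0$ of $2$-cells. Consequently
\begin{equation}\label{eq:count2}
1=\int_U\chi(M_p)\,d\chi+\sum_p\lambda_p .
\end{equation}

Theorem \ref{t:bmy}, applied to the normalization of $(Y,D)$, gives $\chi(U\m C)\ge1$. Comparing with \eqref{eq:local} and \eqref{eq:count2}, we see that $U$ has no Du Val points and no pinch points, and that all $\lambda_p$ vanish. So $H^*_c(U,\Psi)=H^*_c(S_\tau,\Bbbk)$. As $\Psi_{|U}[2]$ is self-dual, we get
\begin{equation}\label{eq:acyclic}
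H^*(U,\Psi)=H^*(S_\tau,\Bbbk)=\Bbbk .
\end{equation}
The Milnor fibres are connected, so $H^1(U,\Bbbk)$ injects into $H^1(U,\Psi)=0$. In particular, $U$ has no connected unramified double cover.

Suppose that $C\neq\emptyset$. The surface $U$ is obtained from its normalization by identifying points $x$ and $\iota(x)$, where $\iota$ is a fixed point free involution of the preimage of $C$. Take two copies of the normalization, and identify $x$ in each copy with $\iota(x)$ in the other. This produces an unramified double cover of $U$, which is connected because $U$ is irreducible. This is a contradiction. Hence $U$ is nonsingular, and it is acyclic by \eqref{eq:acyclic}. The slc surface $Y$ has no double curve, so it is normal. Since $(Y,D)$ is lc and $K_Y+D$ is ample, $\kod(U)=2$. This proves (b).

\step{Step 4. Local triviality.}
By the classification of lc surface pairs \cite[Theorem 4.15]{KM}, at each point of $D$ there are two possibilities. Either $(Y,D)$ is a cyclic quotient of $\bC^2$ with one or both axes as boundary, or the point is of dihedral type. In the second case, some snc boundary of $U$ contains two $(-2)$-curves which meet one and the same component and nothing else. Two rows of the intersection matrix are then congruent modulo $2$. This is impossible, since the matrix is unimodular by Theorem \ref{t:hp}(a). Thus $Y$ has cyclic quotient singularities, $D$ is a tree of nonsingular rational curves, and $H^1(\cO_Y)=H^2(\cO_Y)=0$.

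Restrict the family to a small disc. Then $\operatorname{Pic}\cY=H^2(Y,\bZ)$. The restriction $H^2(Y,\bQ)\to H^2(Y_\tau,\bQ)$ preserves the non-degenerate intersection form, so it is injective. The dimensions of these two spaces are the numbers of components of $D$ and of $D_\tau$. On the other hand, $\cD$ is smooth over the disc at the generic points of $D$. So each component $\cD_j$ of $\cD$ has irreducible general fibre, and distinct $\cD_j$ contain distinct components of $D$. Therefore the two numbers agree, each $\cD_j\cap Y$ is irreducible, and the restriction is bijective.

It follows that, for some $r>0$, the sheaf $\cO(r\cD_j)$ agrees on every fibre with $\tau\neq0$ with a line bundle defined on all of $\cY$. The difference is represented by a sum of fibres. Hence $\cD_j$ is $\bQ$-Cartier. As $U$ is affine, $D$ supports an effective ample divisor. The corresponding combination of the $\cD_j$ is relatively ample near $0$, and so $\cU$ is affine. This proves (a).

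Let $p\in\cD_j\cap Y$ and consider the index one cover of $\cD_j$ at $p$. By inversion of adjunction, $(\cY,Y)$ is plt, so the preimage of $Y$ is normal. This preimage is a connected cover of the germ $(Y,p)$, unramified off $p$, on which the axis $\cD_j\cap Y$ becomes Cartier. It is therefore the universal cover $\bC^2$. So the index one cover is smooth over $T$, and the preimage of $\cD$ has relative normal crossings. Choosing eigen-coordinates we get, near $p$,
\begin{equation}\label{eq:chart}
\cY=(\bC^2_{x,y}/\mu_k)\times T,\qquad \cD=\{x=0\}\ \text{ or }\ \cD=\{xy=0\},
\end{equation}
where $k\geq1$ and $\mu_k$ acts diagonally, and freely off the origin. This proves (c) and completes the proof of Theorem \ref{t:reduction}. \fin

We record one more property:
\begin{equation}\label{eq:reducible}
\text{the curve $D$ is reducible.}
\end{equation}
Otherwise $D$ generates the class group of $Y$, so the ample divisor $K_Y+D$ is linearly equivalent to a positive multiple of $D$. A section of it is a regular $2$-form of logarithmic type on $U$, which contradicts \eqref{eq:deligne}.

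\section{Proof of Theorem \ref{t:exotic}}\label{s:exotic}

Let $S$ be the geometric generic fibre of $f$. As an abstract scheme it is isomorphic to a very general fibre, so Theorem \ref{t:hp} applies to it, and $\kod(S)\in\{1,2\}$. We fix a nonsingular fibre, which we may assume to be $F=F_0$. It is a homology plane by Proposition \ref{p:constant}. We keep the notations $\nu$ and $\tilde h$ of \S\ref{s:prelim}.

\subsection{The case $\kod(S)=2$}
We apply Theorem \ref{t:reduction} to $f$ near $0$. Let $X'=\{f=\tau^n\}\subset X\times T$. It is smooth over $T$, with special fibre $F$. We have a $\mu_n$-equivariant birational map
\[\varphi:X'\dashrightarrow\cY\]
which identifies $X'\m F$ with $\cU\m U$. Our aim is to show that $\varphi$ is an isomorphism onto $\cU$.

\begin{lemma}\label{l:boundary}
Let $\cW\to T$ be a holomorphic submersion whose special fibre $W$ is $\bC$ or a homology plane. Let $\psi:\cW\to\cY$ be a holomorphic map over $T$ which is algebraic on $W$, with $\psi^{-1}(\cD)\subset W$. Then either $\psi(W)\subset U$, or $\psi(W)$ is a point of $D$.
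\end{lemma}

\begin{proof}
Each $\cD_j$ is $\bQ$-Cartier, so $\psi^{-1}(\cD_j)$ is empty or equal to $W$. If the lemma fails, $W$ therefore maps non-constantly to a component $C$ of $D$ and avoids the nodes of $D$. The units of $W$ are constant, so by \eqref{eq:reducible} there is exactly one node on $C$. We may thus view $\psi_{|W}$ as a regular function on $W$.

For the other points $p\in C$, let $k_p$ be the order of the group in \eqref{eq:chart}. Then
\[0<(K_Y+D)\cdot C=-1+\sum_p(1-1/k_p).\]
So there are two points, say $0$ and $1$, of orders $k,l\ge2$. In the chart at $0$, the function $y^k$ is a coordinate on $C$, and $x^jy$ is invariant for some $j\ge0$. The pull-back of $x^k$ is a power of $\tau$ times a unit. The identity $(x^jy)^k=(x^k)^jy^k$ then shows that the divisor of $\psi_{|W}$ is divisible by $k$. Likewise the divisor of $\psi_{|W}-1$ is divisible by $l$.

Since $W$ is factorial with constant units, $\psi_{|W}=h_1^k=h_2^l+1$ for some regular functions $h_1,h_2$. So $W$ dominates the curve $\{h_1^k-h_2^l=1\}$, whose first Betti number is positive. This contradicts $H^1(W,\bQ)=0$.
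\end{proof}

\begin{lemma}\label{l:regular}
The map $\varphi$ is a morphism.
\end{lemma}

\begin{proof}
Suppose that $q\in F$ is a point of indeterminacy. Choose a nonsingular surface germ $\cT\ni q$, transversal to $F$, which meets the indeterminacy locus only at $q$. The base ideal of $\varphi$ restricts to a non-principal ideal on $\cT$, so $\varphi_{|\cT}$ is indeterminate as well.

A further base change preserves this fact and the properties of $(\cY,\cD)$. By semistable reduction for curves we may therefore assume that $\varphi_{|\cT}$ is resolved by successive blow-ups of nonsingular points of the special fibre. Take a shortest such sequence, and let $\psi$ be the resulting holomorphic map. The last exceptional curve $E$ is not contracted by $\psi$, and it meets the rest of the special fibre in one point. Along the complement $E^\circ\simeq\bC$ of this point, $\tau$ is a submersion. By Lemma \ref{l:boundary}, $\Gamma:=\psi(E^\circ)$ lies in $U$. It is a closed curve, with normalization $\bC$.

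Assume that $\Gamma$ has two distinct branches at some point. Take two disjoint small discs in $E^\circ$ which are mapped onto these branches, and move them into the nearby fibres. An isolated intersection of two holomorphic discs in a nonsingular surface persists under deformation. So for small $\tau\ne0$ the images of the two discs meet in $S_\tau$. This is impossible, since $\psi$ is injective over $\tau\neq0$. Hence $\Gamma$ is homeomorphic to $\bC$, which contradicts Theorem \ref{t:hp}(c) for $U$.
\end{proof}

\begin{lemma}\label{l:interior}
We have $\varphi(F)\subset U$.
\end{lemma}

\begin{proof}
Otherwise $\varphi(F)$ is a point $p\in D$, by Lemmas \ref{l:boundary} and \ref{l:regular}. The group $\mu_n$ acts trivially on $F$, so it fixes $p$. Taking a norm, we find a $\mu_n$-invariant rational function $z$ which is a local equation at $p$ of a multiple of $\cD$. Then $z\in\bC(X)$, and $z$ has no zeros or poles near $F$ other than $F$ itself. So $\tilde z$ is a unit on $F$, hence a constant.

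The logarithmic Kodaira dimension is subadditive for morphisms whose general fibre is of log general type \cite[Theorem 1.2]{KP}. Applied to $f:X\m F\to\bC^*$, this gives $\kod(X\m F)\ge2$. Let $\Theta\neq0$ be a regular $r$-canonical form of logarithmic type on $X\m F$. It defines a section of $r(K_\cY+\cD+Y)$. In the chart \eqref{eq:chart}, $z$ is a unit times a power of $x$, or of $xy$. Hence
\[\Theta=h\cdot\Big(\dl z\wedge\dl f\wedge\dl y\Big)^{r},\]
where $h$ is holomorphic on $\cY$ near $p$. We pull this back by $\varphi$. The form $dy/y$ has at most a logarithmic pole along $F$. By Lemma \ref{l:forms}(a), the same is then true of $\Theta/f^r$. This holds on $X'$, hence also on $X$. So $\Theta$ is regular along $F$, contradicting Lemma \ref{l:forms}(c).
\end{proof}

\begin{lemma}\label{l:iso}
The morphism $\varphi:X'\to\cU$ is an isomorphism.
\end{lemma}

\begin{proof}
We localize at $\tau=0$. Let $\cA$ and $R'$ be the coordinate rings of $\cU$ and of $X'$ over $\bC[\tau]_{(\tau)}$. Then $\cA\subset R'$ and $\cA[1/\tau]=R'[1/\tau]$. Let $w$ be the order of vanishing along $U$. If $w(x_i)\ge0$ for $i=1,2,3$, then $\cA=R'$ and we are done. So assume that $w(x_1)<0$.

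Let $G=\bigoplus_dG_d\subset\cO(U)[\tau^{\pm1}]$ be the graded ring associated with the filtration of $R$ by $w$. Set $Q=U/\mu_n$. We claim that $G_0=\cO(Q)$. One inclusion is clear. For the other, an invariant function on $U$ lifts to an invariant element of $\cA\subset R'$. After multiplication by some $q(f)$, where $q\in\bC[t]$ and $q(0)=1$, this lift belongs to $R$.

Consider $\partial=\partial/\partial x_3$. As a rational vector field on $\cU$, it has a pole of finite order along $U$. So the integers $w(\partial h)-w(h)$, for $h\in R$ with $\partial h\neq0$, have a minimum $\delta$. Then $\partial$ induces a non-zero locally nilpotent derivation $\bar\partial$ of $G$, of degree $\delta$. It kills the leading form of $x_1$. This form has non-zero degree, so it is transcendental over $G_0$. Since $G$ has transcendence degree at most $3$, the derivation $\bar\partial$ cannot also kill $G_0$.

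Therefore $\exp(s\bar\partial):G_0\to G[s]$ defines a non-constant polynomial curve through the generic point of $Q$. It follows that $\kod(Q)=-\infty$, which contradicts Proposition \ref{p:quotient}.
\end{proof}

Thus $F\simeq U$ has $\kod=2$, which is the first assertion of Theorem \ref{t:exotic} in this case.

For the second, suppose that all fibres of $f$ are nonsingular. The above then applies at every value $c$. The group $\mu_n$ acts trivially on $F_c\simeq U$, hence on $Y$. In the charts \eqref{eq:chart} its action can therefore be linearized so that it moves only $\tau$. So $(\cY,\cD)/\mu_n$ is a locally trivial family of log canonical models which completes $f$ near $c$. These families agree over the generic point, and they glue to a projective family over $\bC$. By local triviality, a functorial resolution turns it into a log smooth family with the same log canonical model.

By \cite[Theorem A]{WW}, a log smooth family of pairs of log general type which has a relative good minimal model and maximal variation has a base of log general type. Good minimal models exist for surfaces, and $\bC$ is not of log general type. Hence the general fibres of our family of log canonical models are all isomorphic to one pair. The scheme of isomorphisms with the corresponding constant family is finite and unramified over $\bC$ \cite{KP,Ko2}. A component dominating $\bC$ is then a section. So $\bC^3$ is the product of $\bC$ with a surface of log general type, which is absurd.

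\subsection{The case $\kod(S)=1$}
We use the fibration $\pi$ of Theorem \ref{t:hp}(d). Choose two multiple fibres $aC_1$ and $bC_2$ in $S\m L$. If $S\m L$ contains more than two, we choose them so that $\{a,b,m\}\ne\{2,3,5\}$.

The fibration is canonical and its multiple fibres have distinct multiplicities. So $C_1$, $C_2$ and $L$ are defined over $K=\bC(f)$. They have equations $u,v,g$ in the factorial ring $R_K=R\otimes_{\bC[f]}K$, and we take $g$ to be an irreducible element of $R$. The functions $u,v$ have no zeros on the line $L$, so they are constant on it, and we normalize them to be $1$ there. Since $u^a$, $v^b$ and $g^m$ define three members of a pencil, we obtain
\begin{equation}\label{eq:relation}
u^a-v^b=\gamma(f)\,g^m,\qquad u\equiv v\equiv1 \mod gR_K,
\end{equation}
for some $\gamma\in\bC(t)^*$.

Put $\phi=v^b/u^a$ and
\[\theta=\phi^{-1/a}\frac{d\phi}{1-\phi},\qquad
\eta=\dl u\wedge\theta=b\,v^{\,b-1-b/a}\,\frac{du\wedge dv}{u^a-v^b}.\]
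Only the $a$-th powers of these forms are single valued, and all statements about zeros and poles refer to those powers. Both $\theta$ and $\eta$ are of logarithmic type, and $b-1-b/a>0$.

\begin{lemma}\label{l:eta}
Let $u,v$ be algebraically independent regular functions on a nonsingular variety $W$, such that $u=1$ on the set $\{u^a=v^b\}$. Then $\eta$ is regular on $W$. In particular $\kod(W)\ge0$ if $W$ is a surface, and $W$ is not $\bC^3$.
\end{lemma}

\begin{proof}
The second formula for $\eta$ shows that it is regular off $\{u^a=v^b\}$. Let $z$ be a local equation of a component of this set. As $z$ divides $u-1$, the form $du/u$ is $z$ times a logarithmic form. So $\eta$ is regular along this component. If $W=\bC^3$, restriction to a general plane would give $\kod(\bC^2)\ge0$.
\end{proof}

\begin{proposition}\label{p:orders}
We have $\nu(u)=\nu(v)=\nu(\gamma(f))=0$, and $\tilde u,\tilde v$ are algebraically independent.
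\end{proposition}

This proposition implies Theorem \ref{t:exotic}. Indeed, \eqref{eq:relation} then restricts to $F$, and Lemma \ref{l:eta} gives $\kod(F)\ge0$. If all fibres were nonsingular, the proposition would apply to each of them. Then $u,v$ would be polynomials and $\gamma$ a constant, against the last assertion of Lemma \ref{l:eta}.

\begin{proof}[Proof of Proposition \ref{p:orders}]
Note that $\tilde h$ is regular on $F$ for every non-zero $h\in R_K$.

\step{Step 1.} Consider the non-zero form of logarithmic type
\[\Theta=\eta\wedge\dl f=\frac ma\,\dl g\wedge\theta\wedge\dl f .\]
By Lemma \ref{l:eta} it is regular outside finitely many fibres. For $c\ne0$ it equals $\frac{f-c}{f}$ times a form of logarithmic type, so it is regular along $F_c$. By Lemma \ref{l:forms}(c), $\Theta$ has a pole along $F$. We draw three conclusions from this.

\smallskip\noindent
(i) \emph{The function $\tilde g$ is not constant.} This follows from Lemma \ref{l:forms}(a). Since $g$ divides $u-1$ and $v-1$ in $R_K$, we deduce that $\nu(u)\le0$ and $\nu(v)\le0$. We also deduce that $\tilde g$ divides $\tilde u$ if $\nu(u)<0$, and that $\tilde g$ divides $\tilde v$ if $\nu(v)<0$.

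\smallskip\noindent
(ii) \emph{We have $\nu(1-\phi)\le0$.} Otherwise $\phi=1$ on $F$. Write
\[\Theta=-\phi^{-1/a}\,\Xi,\qquad \Xi=\dl u\wedge\frac{d(1-\phi)}{1-\phi}\wedge\dl f .\]
Then $\Xi$ has a pole along $F$, and its residue $\xi$ is a non-zero $2$-form of logarithmic type. The form $\Theta^a$ is a global section of $a(K_X+F)$, so its residue $\pm\xi^a$ is regular on $F$. Hence $\xi$ is regular. This contradicts \eqref{eq:deligne}, because $F$ is acyclic.

\smallskip\noindent
(iii) \emph{The functions $\tilde u,\tilde v$ are algebraically independent.} Indeed,
\[\Theta=b\,\frac{\phi^{1-1/a}}{1-\phi}\;\dl u\wedge\dl v\wedge\dl f ,\]
and the coefficient has non-negative order by (ii). So Lemma \ref{l:forms}(b) applies.

\smallskip
Set $e=-\min\{a\nu(u),b\nu(v)\}\ge0$. Statement (ii) means that $\nu(\gamma(f))=-e$. It remains to prove that $e=0$.

\step{Step 2.} Assume that $e>0$. The facts obtained so far are symmetric in $u$ and $v$, so we may suppose that $a\nu(u)=-e$. Put $\epsilon=1$ if also $b\nu(v)=-e$, and $\epsilon=0$ otherwise. Then
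\begin{equation}\label{eq:leading}
\tilde u^a-\epsilon\tilde v^b=c\,\tilde g^m,\qquad c\in\bC^*,
\end{equation}
and $\tilde g$ divides both $\tilde u$ and $\epsilon\tilde v$. In particular $m\ge2$.

Let $V=\{z_1^a-z_2^b=z_3^m\}\subset\bC^3$ and $V^*=V\m\{0\}$. Let $\Sigma$ be a component of the curve $\{\tilde g=0\}\subset F$. Take a small closed disc $\bD\subset F$ transversal to $\Sigma$ at a general point, and move it to discs $\bD_t\subset F_t$. For small real $t>0$ consider the maps
\[\delta_t=\big(t^{e/a}u,\ t^{e/b}v,\ (t^e\gamma(t))^{1/m}g\big):\bD_t\to V .\]
They avoid the origin, because $u=1$ wherever $g=0$. As $t\to0$ they converge uniformly to $\delta_0=(\tilde u,\epsilon\tilde v,c^{1/m}\tilde g)$, which maps the centre of $\bD$, and only the centre, to the origin. Hence the loop $\delta_0(\partial\bD)$ is null-homotopic in $V^*$.

The projection of $\delta_0$ to $V^*/\bC^*=\bP^1$ extends across the centre. So, if $\bD$ is small, the punctured disc is mapped into an invariant tubular neighbourhood of one $\bC^*$-orbit. One of the coordinates $z_i$ has no zero on this neighbourhood, and it has positive winding number along our loop. The loop is therefore homotopic to a non-zero multiple of the orbit.

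The integers $a,b,m\ge2$ are pairwise coprime. By \cite{Mi}, the orbits have infinite order in $\pi_1(V^*)$ unless $\{a,b,m\}=\{2,3,5\}$. So we are in this exceptional case. Here $V$ is the quotient of $\bC^2$ by the binary icosahedral group, and its coordinates are invariants of degrees $12$, $20$ and $30$. Since the loop is null-homotopic, $\delta_0$ lifts to a holomorphic disc through the origin of $\bC^2$. Consequently
\begin{equation}\label{eq:twelve}
\operatorname{ord}_\Sigma\tilde g\ge12 .
\end{equation}

\step{Step 3.} By our choice of $a$ and $b$, the curves $C_1$ and $C_2$ now support the only multiple fibres in $S\m L$. We first show that, for general $t$, the map
\begin{equation}\label{eq:model}
(u,v,g):F_t\m\{g=0\}\to\{z_1^a-z_2^b=\gamma(t)z_3^m,\ z_3\ne0\}
\end{equation}
is an isomorphism. Since $F_t$ is acyclic, the winding number of $g$ identifies the first homology group of the source with $\bZ$. By the Seifert structure, this group is generated by the classes $c_1,c_2$ of $C_1,C_2$, and a general fibre of $\pi$ has class $ac_1=bc_2$. Hence $c_1=\pm b$ and $c_2=\pm a$, and $g$ has winding number $\pm ab$ on a general fibre. So has $z_3$ on a general $\bC^*$-orbit of the target. Thus \eqref{eq:model} maps each fibre of $\pi$ onto the corresponding orbit, and it has degree one on a general fibre. It is quasi-finite, birational and onto, hence an isomorphism.

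Over a Zariski neighbourhood of $t=0$, let
\[\cV=\{z_1^a-t^{e+b\nu(v)}z_2^b=t^e\gamma(t)z_3^m,\ z_3\ne0\}.\]
This is a smooth affine family with irreducible special fibre $V_0$. The functions $f^{-\nu(u)}u$, $f^{-\nu(v)}v$ and $g$ define a morphism $X\m\{g=0\}\to\cV$ over this neighbourhood. It is an isomorphism over $t\neq0$, and it is dominant on the special fibres by (iii). The two normal affine varieties thus have the same local rings in codimension one. So the morphism is an isomorphism, and
\[F\m\{\tilde g=0\}\simeq V_0 .\]

We compare the groups of units modulo constants. On the left, this group is free on the prime factors of $\tilde g$. If $\epsilon=1$, then $V_0$ is isomorphic to the target of \eqref{eq:model}, and the group is generated by $z_3$. If $\epsilon=0$, then $V_0\simeq\bC^*\times\bC$, and $z_3$ is the $a$-th power of a generator. So $\tilde g$ is a prime element or the $a$-th power of one. Hence $\operatorname{ord}_\Sigma\tilde g\le5$, which contradicts \eqref{eq:twelve}.
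\end{proof}

Theorem \ref{t:exotic} is now proved. \fin

\section{Some consequences of Theorem \ref{t:exotic}}\label{s:conseq}

\begin{proof}[Proof of Theorem \ref{t:main}]
Condition (a) implies all the others, and (b) implies (c).

Assume (c). The fibre is acyclic, since $\bC^3$ and $\bC$ are contractible. The complexes of vanishing cycles of $f$ are zero, since they depend only on the topology of $f$. By A'Campo's theorem \cite{AC}, the monodromy at a critical point has Lefschetz number $0$, so the Milnor fibre there is not acyclic. Hence $f$ has no critical point, and (d) holds.

Condition (f) implies (e) by Proposition \ref{p:constant}(a).

Finally, assume (d) or (e). By Theorem \ref{t:exotic}, the geometric generic fibre has $\kod=-\infty$. It is an affine plane by Theorem \ref{t:hp}(b), and then so are the general fibres. By Theorem \ref{t:kaliman}, $f$ is a coordinate.
\end{proof}

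\begin{proof}[Proof of Theorem \ref{t:planes}]
Let $f$ be an irreducible equation of $P$. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) and (a)$\Rightarrow$(d) are clear. If (c) holds, the general fibre of $f$ is acyclic by Proposition \ref{p:constant}(b), and Theorem \ref{t:main} gives (a).

Assume (d), and let $g$ be an irreducible equation of the second surface $P'$. The Gysin sequence gives
\[H^2\big(\bC^3\m(P\cup P'),\bC\big)\simeq H^1(P\sqcup P',\bC)=0 .\]
By \eqref{eq:deligne}, $\dl f\wedge\dl g=0$, so $f$ and $g$ are algebraically dependent. Hence $f$ is constant on $P'$ and $g$ is constant on $P$. This means that $g$ divides $f-c$ and $f$ divides $g-c'$, for some $c,c'\in\bC^*$. Comparing degrees, we find that $g$ is a constant multiple of $f-c$. So $P'=F_c$, and $f$ is a coordinate by Proposition \ref{p:constant}(a) and Theorem \ref{t:main}.

The same argument shows that every plane disjoint from $P$ is a fibre of $f$. This proves the last assertion.
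\end{proof}

In particular, an algebraic plane in $\bC^3$ which can be straightened by a holomorphic automorphism can be straightened by a polynomial one. Together with the known case of one-dimensional fibres, Theorem \ref{t:main} also describes all polynomial fibrations of $\bC^3$.

\begin{corollary}
Let $f:\bC^3\to\bC^k$, $1\le k\le3$, be a polynomial map with $B(f)=\emptyset$. Then $f$ becomes a linear projection after a polynomial change of coordinates in $\bC^3$.
\end{corollary}

\begin{proof}
For $k=1$ this is Theorem \ref{t:main}. For $k=2$ the map is a submersion whose fibres are contractible curves, hence copies of $\bC$. By \cite{KaM} it is a Zariski locally trivial bundle, and such a bundle over $\bC^2$ is trivial. For $k=3$ the map is a covering, hence an automorphism.
\end{proof}

\end{document}
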